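\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\CC}{\mathcal{C}}

\begin{document}

\title[Backwards uniqueness with cylindrical singularities]{Backwards uniqueness for Ricci flow with Type I cylindrical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed three-dimensional Type I Ricci flow is determined, up to covering, by any open piece of the regular part of its singular time slice. The same holds in every dimension for Type I flows with cylindrical singularities. The singularities need not be symmetric, nondegenerate or isolated. The proof has two steps, like that of Daniels-Holgate and Hershkovits for conical singularities of mean curvature flow, and rests on a new tool: the flow extends holomorphically in time to sectors of every opening less than $2\pi$ with vertex at the singular time. It follows that the past of the flow can be recovered from the singular slice by Borel summation. As an application, three-dimensional Ricci flow through Type I singularities is backwards unique.
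\end{abstract}

\maketitle

\section{Introduction}

A closed Riemannian manifold is the initial slice of exactly one maximal solution $(M,g(t))_{t\in[0,T)}$ of the Ricci flow
\begin{equation}
\partial_t g=-2\Ric ,
\end{equation}
and if $T<\infty$ then the curvature is unbounded as $t\to T$ \cite{H82}. One can also ask whether the flow remembers its past. While the curvature stays bounded it does: by a theorem of Kotschwar \cite{K10}, two complete flows of bounded curvature that agree at their final time agree at all earlier times.

\bigskip

In dimension three the evolution does not stop at $T$. Kleiner and Lott \cite{KL} constructed \emph{singular Ricci flows}, which continue through all singularities, and Bamler and Kleiner \cite{BK} showed that these flows are determined by their initial data. This paper concerns the opposite direction of time. The question is whether information is destroyed when a neck pinches off. For mean curvature flow of surfaces, Daniels-Holgate and Hershkovits \cite{DH} conjectured that it is not. The natural counterpart for Ricci flow is the following.

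\begin{conjecture}[Backwards uniqueness through singularities]\label{conj}
Let $\mathcal M^1,\mathcal M^2$ be three-dimensional singular Ricci flows with closed connected initial slices. If, for some $T>0$, a nonempty open subset of $\mathcal M^1_T$ is isometric to an open subset of $\mathcal M^2_T$, then the two initial slices have isometric universal covers.
\end{conjecture}

The results in the literature that reach a singular time of the Ricci flow concern noncompact solutions: shrinking solitons with a prescribed end \cite{KW15,KW24}, and flows that terminate in a cone \cite{K24}. They do not apply to a closed flow with a neckpinch.

\bigskip

To state our result we recall some terminology. Closed manifolds are assumed to be connected. The \textbf{regular set} $\Omega\subseteq M$ of a closed flow on $[0,T)$ consists of the points having a neighbourhood on which the curvature stays bounded. By Shi's estimates \cite{Shi}, the flow extends smoothly to $\Omega\times[0,T]$. Finite time singularities are divided into two classes.
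\begin{enumerate}[I.]
\item The flow is of \textbf{Type I} if $|\Rm|\le K/(T-t)$ for some $K<\infty$. The neckpinches of \cite{AK} are examples, and this is expected to be the typical behaviour.
\item Otherwise the flow is of \textbf{Type II}. The degenerate neckpinches of \cite{AIK}, in which a cap collapses, are examples.
\end{enumerate}
For $1\le k\le n-2$ let $\CC_k=(\R^k\times S^{n-k},g_{\mathrm{cyl}})$, where $g_{\mathrm{cyl}}=dy^2+g_S$ and $g_S$ is the round metric with $\Ric=\frac12 g_S$.

\begin{definition}[Cylindrical singularities]
A closed Type I flow has \textbf{cylindrical singularities} if for every $x\in M\setminus\Omega$ there is a $k=k(x)$ such that $(M,(T-t)^{-1}g(t),x)$ converges to $\CC_k$ in the pointed smooth topology as $t\to T$.
\end{definition}

By \cite{CM}, it is enough to have this convergence along one sequence of times. Our main theorem is as follows.

\begin{theorem}[Backwards uniqueness at Type I singularities]\label{main}
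Let $(M_i,g^i(t))_{t\in[0,T)}$, $i=1,2$, be closed $n$-dimensional Type I Ricci flows with regular sets $\Omega_i$. Assume that $n=3$, or that both flows have cylindrical singularities. Let $U\subseteq\Omega_1$ be a nonempty open set, and let $\varphi:U\to\Omega_2$ be an embedding with $\varphi^*g^2(T)=g^1(T)$. Then
\[
\varphi^*g^2(t)=g^1(t)\quad\text{on $U$, for every }t\in[0,T].
\]
Moreover, there is a diffeomorphism $\Phi$ between the universal covers which is an isometry of the lifted metrics for every $t\in[0,T)$. If the $M_i$ are simply connected and $U$ is connected, $\Phi$ can be chosen to extend $\varphi$.
\end{theorem}

\begin{remark}
Nothing is assumed about the size of the singular set or the rate of convergence to the cylinder, and the cylinder may vary from point to point. Covers cannot be avoided in the conclusion, since a flow is locally isometric to each of its covers.
\end{remark}

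\begin{remark}[Singularities create no symmetry]
Take the two flows to be equal and simply connected. The theorem then says that every isometry between connected open subsets of $(\Omega,g(T))$ is the restriction of an isometry of $(M,g(0))$.
\end{remark}

Call a singular Ricci flow $\mathcal M$ \textbf{Type I up to time $T$} if for every $t_0\in(0,T]$ there are $\delta>0$ and $K<\infty$ such that $|\Rm|\le K/(t_0-t)$ on $\mathcal M_t$ for $t\in[t_0-\delta,t_0)$.

\begin{corollary}[Backwards uniqueness through Type I singularities]\label{cor_sing}
Conjecture \ref{conj} holds if both flows are Type I up to time $T$.
\end{corollary}

The proof also yields a formula for the past. Note that the Ricci flow equation expresses every derivative $\partial_t^kg(x,T)$ through spatial derivatives of $g(T)$ at $x$.

\begin{corollary}[Reconstruction by Borel summation]\label{cor_borel}
Let $g(t)$ be one of the flows in Theorem \ref{main}, and let $x\in\Omega$. The series
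\[
b(u)=\sum_{k\ge0}\frac{(-u)^k}{(k!)^2}\,\partial_t^kg(x,T)
\]
converges near $u=0$ and continues analytically along $[0,\infty)$. For all small $\tau>0$,
\[
g(x,T-\tau)=\frac1\tau\int_0^\infty e^{-u/\tau}\,b(u)\,du .
\]
\end{corollary}

\begin{remark}[What is not proved]
Our argument does not cover Type II singularities, so we do not prove Conjecture \ref{conj} in full.
\end{remark}

\subsection{Comparison to previous works}

The closest earlier work is \cite{DH}, where backwards uniqueness is proved for compact mean curvature flows at isolated asymptotically conical singularities. Our proof has a two-step structure similar to the one in that paper. Write $\tau=T-t$. Its authors show that equality of the final slices forces the two flows to approach each other like $\exp(-\tau^{-\beta})$ and, separately, that such a rate forces the flows to coincide. The difficulty is to make the two exponents meet. A Type I bound alone gives the second step only for large $\beta$, whereas the first step cannot be expected to give more than $\beta=1$. The key idea of \cite{DH} is to lower the exponent needed in the second step by using that the flow is nearly self-similar where its curvature is large. They do this by adding a Gaussian Carleman estimate on the core of the singularity to a global estimate of Lees--Protter type \cite{LP}.

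Two features of our problem call for a different method.
\begin{enumerate}[(A)]
\item In \cite{DH} the decay is carried from the smooth region to the singular point across a conical region, by the method of \cite{ESS,W}. A cylindrical singularity has no such region. Its tangent flow has no regular points at the final time, and we assume no asymptotic profile for the final slice.
\item There is no analogue of the height of one flow over the other. The usual gauge for comparing Ricci flows comes from a forward parabolic equation, and cannot be prescribed at the final time.
\end{enumerate}

We deal with (A) by proving a conditional uniqueness theorem whose hypothesis and conclusion concern a single point. Decay then never has to be carried into the singular region. The theorem rests on analyticity in time. Smooth closed Ricci flows are analytic in time \cite{K15}, but the radius of convergence given by that result tends to zero at a singularity. We need to continue the flow in complex time \emph{around} $T$, beyond the line $\re t=T$.

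Complex detours around a blow-up time go back to Masuda \cite{Mas}, who treated nearly constant solutions of a semilinear heat equation; see also \cite{Stu}. Borel summation in time was studied for the linear heat equation in \cite{LMS}. For (B) we follow Kotschwar \cite{K10} in regarding Ricci flow as a parabolic equation for the curvature coupled to an ODE for the metric. Holomorphy is obtained by the parameter trick, as in \cite{An}.

\subsection{Proof outline}

From now on we write $g_\tau=g(T-\tau)$, so that $\partial_\tau g=2\Ric$ and the singular time is $\tau=0$. Near self-similarity enters through the following condition.

\begin{definition}[ODE type]
A closed Ricci flow is of \textbf{ODE type} if it is of Type I and $\tau^{3/2}\sup_M|\nabla\Ric|_{g_\tau}\to0$ as $\tau\to0$.
\end{definition}

Theorem \ref{validity} shows that the flows in Theorem \ref{main} are of ODE type. This is the only way in which the hypotheses are used, so Theorem \ref{main} and Corollary \ref{cor_borel} hold for all flows of ODE type. In the next two statements, tensors at a point are measured in any fixed norm.

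\begin{theorem}[Rate of convergence]\label{rate}
Let $g^1_\tau,g^2_\tau$ be smooth solutions of $\partial_\tau g=2\Ric$ on $U\times[0,T]$, not necessarily complete, with $g^1_0=g^2_0$. For every $x\in U$ there is $c>0$ such that
\[
|g^1_\tau(x)-g^2_\tau(x)|=O(e^{-c/\tau})\qquad\text{as }\tau\to0 .
\]
\end{theorem}

\begin{theorem}[Conditional uniqueness]\label{cond}
Let $(M_i,g^i_\tau)_{\tau\in(0,T]}$ be of ODE type. Let $x_i\in M_i$ be any points, and let $L:T_{x_1}M_1\to T_{x_2}M_2$ be linear. If
\[
|g^1_\tau(x_1)-L^*g^2_\tau(x_2)|=O\big(\exp(-\tau^{-\beta})\big)\qquad\text{for some }\beta>\tfrac12,
\]
then $g^1_\tau(x_1)=L^*g^2_\tau(x_2)$ for every $\tau\in(0,T]$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} (Backwards uniqueness at Type I singularities)]
Both flows are of ODE type by Theorem \ref{validity}. Fix $x\in U$. Theorem \ref{rate}, applied to $g^1$ and $\varphi^*g^2$, gives the hypothesis of Theorem \ref{cond} with $L=d\varphi_x$ and $\beta=3/4$. Hence $\varphi^*g^2(t)=g^1(t)$ on $U$ for all $t$.

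Fix $t_1\in(0,T)$. The metrics $g^i(t_1)$ are real analytic \cite{Ban}. A lift of the restriction of $\varphi$ to a small ball therefore extends to an isometry $\Phi$ of the universal covers at time $t_1$ \cite[Ch.~VI, Corollary 6.4]{KN}. The lifted flows $\tilde g^1(t)$ and $\Phi^*\tilde g^2(t)$ have the same Taylor series at $t_1$. They are analytic in $t\in(0,T)$ by \cite{K15}, so they coincide. Finally, two isometric embeddings of a connected open set that agree on a ball agree everywhere.
\end{proof}

Theorem \ref{rate} is local, and follows from a Gevrey estimate in time. We now explain Theorem \ref{cond}. A bounded holomorphic function on a sector $|\arg\tau|<\theta$ that decays like $\exp(-\tau^{-\beta})$ along the real axis must vanish when $\beta>\pi/(2\theta)$. Lowering the exponent thus amounts to widening the sector on which the flow is holomorphic. To get below $\beta=1$ we need $\theta>\pi/2$, and we will reach every $\theta<\pi$.

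On the cylinder $dy^2+\tau g_S$, the heat equation along a complex path $\tau(s)$ reads
\[
\partial_su=-\tau'\,\Delta_{\R^k}u-\frac{\tau'}{\tau}\,\Delta_Su .
\]
It is forward parabolic as long as both $\re\tau$ and $|\tau|$ decrease. A logarithmic spiral starting at $\tau=1$ can reach any argument in $(-\pi,\pi)$ while respecting these two constraints. At each small scale, a flow of ODE type is everywhere close to a flow with parallel Ricci tensor, to which the same computation applies. We solve the Ricci flow along such spirals as a perturbation of this model. Each spiral starts on the real axis, from the true flow, so errors do not accumulate from one scale to the next.

\bigskip

We finish the outline with the application to singular flows.

\begin{proof}[Proof of Corollary \ref{cor_sing}]
The points of $\mathcal M^i_T$ whose worldlines extend back to time $0$ form an open set, which has full measure by \cite[Theorem 7.1]{KL}. After shrinking the given open set to a connected set $U$, we may assume that all worldlines through $U$ and through its isometric image reach time $0$. Pulling back along them gives smooth Ricci flows $g^1(t),g^2(t)$ on $U\times[0,T]$ with $g^1(T)=g^2(T)$.

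Let $t_*$ be the smallest time such that the two agree on $[t_*,T]$, and suppose $t_*>0$. Scalar curvature is proper on $\mathcal M^i_{\le T}$ \cite[Definition 1.6]{KL}. The Type I bound therefore shows that, over some interval $[t_*-\delta,t_*)$, each $\mathcal M^i$ is a finite union of ordinary closed Type I flows. Our worldlines lie in the regular set of one of these. Theorem \ref{main} gives agreement on $[t_*-\delta,t_*]$, a contradiction.

So $t_*=0$. For a short initial time both flows are smooth and closed, and the second paragraph of the preceding proof gives the isometry of universal covers.
\end{proof}

\subsection{Organization}
Section \ref{sec_pre} describes flows of ODE type and shows that the flows in Theorem \ref{main} belong to this class. For $n\ge4$ this requires a Liouville theorem, which we derive from work of Bamler and Lai \cite{BL}. The case $n=3$ does not use \cite{BL}. Section \ref{sec_cond} contains the holomorphic extension and the proof of Theorem \ref{cond}. Theorem \ref{rate} and Corollary \ref{cor_borel} are proved in Section \ref{sec_rate}.

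\section{Preliminaries}\label{sec_pre}

We will use complex-valued symmetric $2$-tensors on the real manifold $M$. If such a tensor $\gamma$ is nondegenerate, the Christoffel formula defines a connection $D$ on complex tensors. For a symmetric $2$-tensor $h$ we set
\begin{equation}\label{lich}
(\LL_\gamma h)_{ij}=\gamma^{kl}\big(D_kD_lh_{ij}-[D_k,D_i]h_{jl}-[D_k,D_j]h_{il}\big).
\end{equation}
For Riemannian $\gamma$ this is the Lichnerowicz Laplacian. The variation formula for the Ricci tensor and the contracted Bianchi identity give, along a Ricci flow,
\begin{equation}\label{ric_ev}
\partial_t\Ric=\LL_g\Ric .
\end{equation}
Let $\nabla$ be the connection of a Riemannian background metric. Then $\Gamma=D-\nabla$ has the form $\gamma^{-1}*\nabla\gamma$, where $*$ denotes a universal linear combination of contractions, and
\begin{equation}\label{lich_exp}
\LL_\gamma h=\gamma^{kl}\nabla_k\nabla_lh+\gamma^{-1}*\big([\nabla,\nabla]h+\Gamma*\nabla h+\nabla\Gamma*h+\Gamma*\Gamma*h\big).
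\end{equation}
We will use the term $[\nabla,\nabla]h=\Rm*h$ in two ways. It has order zero as an operator on $h$, and it is small whenever $\nabla^2h$ is small.

For a closed Type I flow, Shi's estimates \cite{Shi} and Perelman's noncollapsing theorem \cite[Section 4]{P} show that the metrics $\sigma^{-1}g_\sigma$, $0<\sigma\le T/2$, satisfy
\begin{equation}\label{bdd_geo}
|\nabla^j\Rm|\le K_j\quad(j\ge0),\qquad \operatorname{inj}\ge\iota>0,
\end{equation}
with constants independent of $\sigma$. By Hamilton's compactness theorem, any sequence of pointed flows $(M,\sigma_i^{-1}g(T+\sigma_it),x_i)$ with $\sigma_i\to0$ subconverges to a complete flow on $(-\infty,0)$. The limit satisfies $|\Rm|\le K/|t|$ and is $\kappa$-noncollapsed at all scales. We call it a \textbf{blow-up limit}.

\subsection{Analytic structure of flows of ODE type}

\begin{lemma}[Structure at small scales]\label{structure}
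For a flow of ODE type there is a nondecreasing function $\varepsilon(\sigma)$, tending to $0$ as $\sigma\to0$, such that $\bar g=\sigma^{-1}g_\sigma$ has the following properties.
\begin{enumerate}
\item $|\nabla^j\Ric|\le\varepsilon(\sigma)$ for $1\le j\le 6$.
\item The eigenvalues of $2\Ric$ with respect to $\bar g$ lie in $[-\varepsilon(\sigma),1+\varepsilon(\sigma)]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) follows by interpolating between the definition and \eqref{bdd_geo}.

For (2), fix a point and consider the endomorphism $A=2\tau g_\tau^{-1}\Ric$, whose eigenvalues are uniformly bounded. We have
\[
\tau\partial_\tau A=A-A^2+E,\qquad E=2\tau^2g_\tau^{-1}\partial_\tau\Ric .
\]
By \eqref{lich}, \eqref{ric_ev} and (1), $\sup_M|E|\to0$. Given $\delta>0$, choose $\tau_\delta$ with $|E|\le\delta/2$ for $\tau\le\tau_\delta$. Let $\mu$ be the largest or the smallest eigenvalue of $A$. It is locally Lipschitz, and $d\mu/d\log\tau\le\mu-\mu^2+\delta/2$ almost everywhere on $(0,\tau_\delta]$. Hence
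\[
\frac{d\mu}{d\log\tau}\le-\frac\delta2\qquad\text{wherever }\mu\notin(-\delta,1+\delta).
\]
If $\mu\ge1+\delta$ at some $\tau\le\tau_\delta$, then $\mu\to\infty$ as $\tau$ decreases to $0$, which is impossible. If $\mu(\tau)\le-\delta$, then $\mu(\tau_\delta)\le-\frac\delta2\log(\tau_\delta/\tau)$. This is impossible once $\tau$ is below a threshold independent of the point.
\end{proof}

\subsection{Validity of the ODE type assumption}

The goal of this subsection is the following.

\begin{theorem}[Cylindrical singularities are of ODE type]\label{validity}
A closed Type I Ricci flow is of ODE type if $n=3$, or if it has cylindrical singularities.
\end{theorem}

\begin{proof}[Proof for $n=3$]
Otherwise some blow-up limit has $\nabla\Ric\neq0$ at its base point at time $-1$. By the Hamilton--Ivey estimate \cite{H95} the limit has nonnegative curvature. Its universal cover, restricted to $t\le-1$, is thus a simply connected Type I ancient $\kappa$-solution. Such a solution is a round shrinking $S^3$ or $\R\times S^2$ \cite{Ni,Hal,Z}; see also \cite[Theorem 1.3]{LR}. Both have parallel curvature, a contradiction.
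\end{proof}

In higher dimensions the curvature has no a priori sign. We replace the classification above by an analogue of the Liouville theorem of Merle and Zaag \cite{MZ} for the semilinear heat equation. Its proof uses the following results. They are Theorems 1.8(b), 1.1, 1.3, 1.6 and 1.7 of \cite{BL}, stated in the gauge described in Section 1.4 of that paper.

\begin{theorem}[Bamler--Lai \cite{BL}]\label{BL}
Let $(N,g(t))_{t<0}$ be a complete connected Ricci flow with bounded curvature on compact time intervals, and let $p\in N$.

There is a neighbourhood $\mathcal U$ of $\CC_k$ in the pointed smooth topology, depending only on $n$ and $k$, such that if $(N,|t|^{-1}g(t),p)\in\mathcal U$ for all $t<0$, then the flow is the round shrinking cylinder.

Suppose instead that $(N,|t|^{-1}g(t),p)\to\CC_k$ as $t\to-\infty$, and put $s=\log|t|$. Then one of the following holds.
\begin{enumerate}[(a)]
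\item The flow is a round shrinking cylinder.
\item After a parabolic rescaling, every time slice contains a copy of the region $\{r>r_0\}$ of $\R^{k-1}\times(\text{Bryant soliton})$, where $r$ is the distance to the set of tips. The two metrics differ there by at most $Ce^{-cr}$ in $C^2$, with constants independent of $t$.
\item There are time-dependent coordinates in $\CC_k$, in which $p$ stays in a bounded set, such that
\begin{equation}\label{quad}
|t|^{-1}g(t)=g_{\mathrm{cyl}}+P_t(y)\,g_S+b_t+o(1/s)\qquad\text{in }C^\infty_{\mathrm{loc}} .
\end{equation}
Here $P_t$ is a quadratic polynomial on $\R^k$ and $b_t$ is a constant symmetric form on $\R^k$. Their coefficients are $O(1/s)$, and $|\nabla^2P_t|\ge c/s$.

Moreover, there is an ancient flow $g'(t)$ with nonnegative curvature operator such that, for every $A$ and in suitable coordinates of this kind, $|t|^{-1}g(t)$ and $|t|^{-1}g'(t)$ are both $C^2$-close to $g_{\mathrm{cyl}}$ on $\{|y|\le A\sqrt{\log s}\}$, and differ there by $O(s^{-A})$ in $C^2$.
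\end{enumerate}
\end{theorem}

\begin{theorem}[Liouville theorem]\label{liouville}
Let $(N,g(t))_{t<0}$ be a complete connected Ricci flow with $|\Rm|\le K/|t|$, such that $(N,|t|^{-1}g(t),p)\to\CC_k$ as $t\to-\infty$. Then it is a round shrinking cylinder, with extinction time in $[0,\infty)$.
\end{theorem}

The proof combines distance distortion with comparison geometry, as \cite{LR} does for nonnegatively curved flows.

\begin{proof}
The curvature of the Bryant soliton is comparable to $1/r$ for large $r$. So in case (b) of Theorem \ref{BL}, $\sup_N|\Rm|$ is bounded below independently of $t$, contradicting $|\Rm|\le K/|t|$. It remains to exclude (c).

For large $s$ consider the flow $\hat g(t)=e^{-s}g(e^st)$ on $[-1,t_1]$, where $t_1=-s^{-4}$. Unless stated otherwise, all quantities refer to $\hat g$, and $o(1)$ refers to $s\to\infty$ along a sequence, which we refine as needed.

\smallskip
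\emph{Step 1: the curvature is almost nonnegative on a large ball.}
Let $\nu\ge0$ be the negative part of the lowest eigenvalue of the curvature operator. The reaction term in the evolution of $\Rm$ is quadratic, and it is nonnegative on nonnegative operators \cite{H86}. Comparing its values at $\Rm$ and $\Rm+\nu\,\mathrm{Id}$ gives $(\partial_t-\Delta)\nu\le C|\Rm|\nu$ in the barrier sense where $\nu>0$; compare \cite{BCW}. Hence, for some $C_0=C_0(n,K)\ge1$, the function $w=|t|^{C_0}\nu$ is a subsolution of the heat equation with $w\le C_0$. By (c),
\[
w(\cdot,-1)\le C_As^{-A}\quad\text{on }B_{-1}(p,L),\qquad L=\tfrac A2\sqrt{\log s}.
\]

Let $\varrho=(d_t(p,\cdot)^2+|t|)^{1/2}$. Then $|\nabla\varrho|\le1$ and $(\partial_t-\Delta)\varrho\ge-C_1|t|^{-1/2}$ in the barrier sense, with $C_1=C_1(n,K)$. This follows from \cite[Lemma 8.3(a)]{P} where $d_t(p,\cdot)\ge\sqrt{|t|}$, and from Laplacian comparison elsewhere. So with $\lambda=L/4$, the function
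\[
\psi=C_0\exp\Big(\lambda(\varrho-L)+\lambda^2(t+1)+2C_1\lambda\big(1-\sqrt{|t|}\big)\Big)
\]
is a supersolution. It tends to infinity at spatial infinity, and $w\le C_As^{-A}+\psi$ at $t=-1$. By the maximum principle this inequality persists. On $\{\varrho\le L/2\}$, for $t\in[-1,t_1]$, we obtain
\begin{equation}\label{almost_pos}
\nu\le s^{4C_0}\Big(C_As^{-A}+C_0e^{-L^2/16+C_1L/2}\Big)=o(1),
\end{equation}
once $A$ is fixed large enough.

\smallskip
\emph{Step 2: long minimizing geodesics leave a cross-section in all directions.}
By \eqref{quad}, the metrics $s^4\hat g(t_1)$ converge to $g_{\mathrm{cyl}}$, and $s$ times the corresponding polynomial subconverges to a nonconstant polynomial $P$. Fix $y_0$ with $\nabla P(y_0)\ne0$. Let $\Sigma\subset N$ be the sphere $\{y_0\}\times S^{n-k}$ in these coordinates. It lies within $\hat g(t_1)$-distance $o(1)$ of $p$.

Let $e_1,\dots,e_k$ be the standard basis of $\R^k$, put $e_{-i}=-e_i$, and fix a large constant $\Lambda$. Since $(N,\hat g(-1),p)\to\CC_k$, there are points $q_{\pm1},\dots,q_{\pm k}$ with
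\[
d_{-1}(p,q_i)=\Lambda+o(1),\qquad d_{-1}(q_i,q_j)=\Lambda|e_i-e_j|+o(1).
\]
Between the times $-1$ and $t_1$ these distances decrease by at most $C(n,K)$, by \cite[Lemma 8.3(b)]{P}. They increase by at most $o(1)$, by \eqref{almost_pos} and $L\to\infty$.

We now work at time $t_1$. Let $\gamma_i$ be a unit speed shortest geodesic from $\Sigma$ to $q_i$. By \eqref{almost_pos} and Hessian comparison, for $j\neq i$ the function $u\mapsto d(\gamma_i(u),q_j)^2$ has second derivative at most $2+o(1)$ in the barrier sense. Comparing with its values at the two endpoints, we get for $u=O(s^{-2})$
\[
d(\gamma_i(u),q_j)\ge d(\gamma_i(0),q_j)-u\big(\langle e_i,e_j\rangle+C/\Lambda\big),
\]
where $C=C(n,K)$. Also $d(\gamma_j(u'),q_j)=d(\Sigma,q_j)-u'\le d(\gamma_i(0),q_j)-u'$. Therefore
\begin{equation}\label{spread}
d(\gamma_i(u),\gamma_j(u'))\ge u'-u\big(\langle e_i,e_j\rangle+C/\Lambda\big).
\end{equation}

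In the metrics $s^4\hat g(t_1)$, the $\gamma_i$ subconverge to rays in $\CC_k$ normal to $\{y_0\}\times S^{n-k}$. Denote their directions by $v_i\in\R^k$. Passing to the limit in \eqref{spread}, and then letting $u'\to\infty$ and $u\to\infty$ in this order, gives
\[
\langle v_i,v_j\rangle\le\langle e_i,e_j\rangle+C/\Lambda\qquad(i\ne j).
\]
For large $\Lambda$, the $v_i$ are thus close to an orthonormal basis together with its negatives. In particular, there is an $i$ with $\langle v_i,\nabla P(y_0)\rangle<0$.

\smallskip
\emph{Step 3: second variation.}
By \eqref{quad}, the mean curvature vector of $\Sigma$ in the metric $s^4\hat g(t_1)$ is $-\frac{n-k}{2s}\nabla P(y_0)+o(1/s)$, uniformly on $\Sigma$. Scaling back to $\hat g(t_1)$, we find
\[
\langle\vec H,\gamma_i'(0)\rangle\ge cs\qquad\text{for some }c>0 .
\]
Let $\ell=\Lambda+O(1)$ be the length of $\gamma_i$. Apply the second variation formula to the fields $(1-u/\ell)E_a(u)$, where the $E_a$ are parallel along $\gamma_i$ and start from an orthonormal basis of $T\Sigma$. Since $\gamma_i$ minimizes the distance from $\Sigma$ to $q_i$, \eqref{almost_pos} gives
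\[
\langle\vec H,\gamma_i'(0)\rangle\le\frac{n-k}{\ell}+o(1).
\]
These two inequalities are incompatible for large $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{validity} for cylindrical singularities]
Suppose that $\tau_i\to0$ and
\begin{equation}\label{bad}
\tau_i^{3/2}|\nabla\Rm|(x_i,\tau_i)\ge c>0 .
\end{equation}
We may assume $x_i\to x\in M$. Then $x\notin\Omega$; let $\CC_k$ be its cylinder.

The complete pointed manifolds satisfying \eqref{bdd_geo} form a compact metrizable space. Let $\mathcal D(z,\tau)$ be the distance in this space from $(M,\tau^{-1}g_\tau,z)$ to $\CC_k$. It is continuous in $(z,\tau)$. Choose $\delta>0$ such that the closed $\delta$-ball about $\CC_k$ lies in the neighbourhood $\mathcal U$ of Theorem \ref{BL}. Choose $\tau_0$ with $\mathcal D(x,\cdot)\le\delta/2$ on $(0,\tau_0]$. For large $i$, let $\sigma_i\in[\tau_i,\tau_0]$ be minimal such that $\mathcal D(x_i,\cdot)\le\delta$ on $[\sigma_i,\tau_0]$. By continuity, $\sigma_i\to0$.

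Take a blow-up limit at the points $x_i$ and scales $\sigma_i$. Its normalized slices are $\delta$-close to $\CC_k$ for $t\le-1$. By the first part of Theorem \ref{BL}, each of its blow-down limits at the base point is the cylinder. Theorem \ref{liouville} now shows that the blow-up limit is a shrinking cylinder with some extinction time $t_*\ge0$. As its curvature is parallel, \eqref{bad} forces $\tau_i/\sigma_i\to0$. In particular $\mathcal D(x_i,\sigma_i)=\delta$ for large $i$, and so $t_*>0$.

The limit therefore has uniformly bounded geometry on $[-1,0)$. Apply pseudolocality \cite[Theorem 10.3]{P} to the rescaled flows, starting at a fixed time close to $0$, and then Shi's local estimates. This gives $|\nabla\Rm|(x_i,\tau_i)\le C\sigma_i^{-3/2}$ for large $i$, which contradicts \eqref{bad}.
\end{proof}

\section{A conditional uniqueness theorem via complex time}\label{sec_cond}

Theorem \ref{cond} will be deduced from the following statement about a single flow.

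\begin{theorem}[Holomorphic extension around the singular time]\label{sector}
Let $(M,g_\tau)_{\tau\in(0,T]}$ be of ODE type, and let $\theta\in(\pi/2,\pi)$. There are $\tau_\theta>0$ and $C,N<\infty$ such that $\tau\mapsto g_\tau$ extends from $(0,\tau_\theta)$ to a holomorphic map on
\[
S_\theta=\{\tau\in\mathbb C:\ 0<|\tau|<\tau_\theta,\ |\arg\tau|<\theta\},
\]
with values in the continuous complex symmetric $2$-tensors on $M$. With respect to a fixed metric, $|g_\tau|\le C|\tau|^{-N}$ on $S_\theta$.
\end{theorem}

We first choose the spirals. Fix $\theta$, take $\ell\in(0,1]$ so small that $\arctan\frac{\pi}{4\ell}>\theta-\frac\pi2$, and set
\[
Q=\{\zeta\in\mathbb C:\ \ell<\re\zeta<2\ell,\ |\im\zeta|<\theta\}.
\]
For $\zeta\in\overline Q$ we use the path $s\mapsto e^{-s\zeta}$, $s\in[0,1]$, and write $a_\zeta(s)=\zeta e^{-s\zeta}$ for minus its velocity.

\begin{lemma}[Parabolicity along the spirals]\label{spiral}
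There is $c=c(\theta)>0$ such that for $\zeta\in\overline Q$, $s\in[0,1]$ and $\mu\in[-c,1+c]$, the number $m=1-\mu+\mu e^{-s\zeta}$ satisfies $|m|\ge c$ and $\re(a_\zeta(s)/m)\ge c$.
\end{lemma}

\begin{proof}
We claim that $\re a_\zeta(s)>0$. By conjugation we may assume $y=\im\zeta\ge0$. An argument of $a_\zeta(s)$ is $\arg\zeta-sy$, which is less than $\pi/2$. If $y<\pi/2$, it is clearly greater than $-\pi/2$. If $y\ge\pi/2$, then $\arg\zeta\ge\arctan\frac{\pi}{4\ell}>\theta-\frac\pi2$, and the same follows from $sy\le\theta$. This proves the claim.

For $\mu\in[0,1]$, the number
\[
\frac{m}{a_\zeta(s)}=\frac{1-\mu}{a_\zeta(s)}+\frac{\mu}{\zeta}
\]
is a convex combination of two numbers with positive real part. So $m\ne0$ and $\re(a_\zeta(s)/m)>0$. The lemma follows by compactness and continuity.
\end{proof}

Next we need a linear estimate that does not depend on the diameter of the rescaled manifold. Let $(M,\bar g)$ be closed and satisfy \eqref{bdd_geo}, with connection $\nabla$. We define parabolic H\"older norms of tensors as the supremum of the norms of their components over all normal coordinate balls of a fixed small radius. For $b\in(0,1]$, consider the spaces of complex symmetric $2$-tensors
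\[
Y_b=C^{\frac12,\frac14}(M\times[0,b]),\qquad X_b=\{w\in C^{2+\frac12,1+\frac14}(M\times[0,b]):\ w(\cdot,0)=0\}.
\]
Put $X=X_1$ and $Y=Y_1$. We use the same notation for norms of other tensors.

\begin{lemma}[Linear estimate]\label{linear}
Let $Iw(s)=\int_0^sa(s')w(s')\,ds'$ and
\[
\mathcal Pw=\partial_sw-A^{kl}\nabla_k\nabla_lw-\sum_{j\le1}B_j(\nabla^jw)-\sum_{j\le2}E_j(\nabla^jIw),
\]
where $a$ is a complex function of $s$, $A$ is a complex symmetric tensor, and $B_j,E_j$ are complex bundle maps. Suppose that all these coefficients have $Y$-norm at most $\Lambda$, and that $\re A(\xi,\xi)\ge\Lambda^{-1}|\xi|^2$ for real covectors $\xi$. Then $\mathcal P:X\to Y$ is invertible, and $\|\mathcal P^{-1}\|$ is bounded in terms of $n$, $\Lambda$ and the constants in \eqref{bdd_geo}.
\end{lemma}

\begin{proof}
On $\R^n$, the operator $\partial_s-A^{kl}\partial_k\partial_l$ acting on complex functions is a real $2\times2$ system. The eigenvalues of its spatial symbol are $-A(\xi,\xi)$ and its conjugate, so it is uniformly parabolic in the sense of Petrovskii. The Schauder estimate for the Cauchy problem \cite[Ch.~VII, \S10]{LSU} bounds the $C^{2+\frac12,1+\frac14}$ norm of a solution with zero initial data by the $C^{\frac12,\frac14}$ norm of the right-hand side. The constant is uniform over time intervals $[0,b]\subseteq[0,1]$.

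Apply this in each coordinate ball to the components of $w$ times a spatial cutoff, extending $A$ by interpolation with the identity. With $\mathsf m(b)=\|w\|_{X_b}$ we get
\[
\mathsf m(b)\le C\Big(\|\mathcal Pw\|_Y+\sum_{j\le1}\|\nabla^jw\|_{Y_b}+\sum_{j\le2}\|I\nabla^jw\|_{Y_b}\Big).
\]
Below, suprema are over $M\times[0,b]$. For any tensor $f$, the integral $If$ is Lipschitz in time with constant $C\sup|f|$, and its spatial H\"older norm is bounded by $C$ times the time integral of that of $f$. Hence
\[
\|If\|_{Y_b}\le C\sup|f|+C\int_0^b\|f\|_{Y_s}\,ds .
\]
By interpolation, for every $\eta>0$,
\[
\sum_{j\le1}\|\nabla^jw\|_{Y_b}+\sup|\nabla^2w|\le\eta\,\mathsf m(b)+C_\eta\sup|w| ,
\]
with $C_\eta$ independent of $b$. Also $\sup|w|\le C\int_0^b\mathsf m$, since $w(\cdot,0)=0$. Taking $\eta$ small, we arrive at
\[
\mathsf m(b)\le C\|\mathcal Pw\|_Y+C\int_0^b\mathsf m(s)\,ds .
\]
Gronwall's inequality gives $\|w\|_X\le C\|\mathcal Pw\|_Y$.

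This estimate holds uniformly along the segment joining $\mathcal P$ to the invertible operator $\partial_s-\Delta_{\bar g}$. So $\mathcal P$ is invertible by the method of continuity.
\end{proof}

\begin{lemma}[Extension at one scale]\label{one_scale}
For a flow of ODE type there are $\sigma_0>0$ and $C<\infty$ such that the following holds for $\sigma\le\sigma_0$. The map
\[
(\ell,2\ell)\ni\zeta\longmapsto\sigma^{-1}g_{\sigma e^{-\zeta}}
\]
extends holomorphically to $Q$, with values in the continuous complex symmetric $2$-tensors. The extension is bounded by $C$ with respect to $\bar g=\sigma^{-1}g_\sigma$.
\end{lemma}

\begin{proof}
We use $\bar g$ as the background metric and write $\bar h=\Ric(\bar g)$. All constants below are independent of $\sigma$ and of $\zeta\in Q$. For $v\in X$ define
\begin{align*}
\gamma_\zeta[v](s)&=\bar g-2(1-e^{-s\zeta})\bar h-2\int_0^sa_\zeta(s')v(s')\,ds',\\
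F(\zeta,v)&=\partial_sv-a_\zeta\,\LL_{\gamma_\zeta[v]}(\bar h+v).
\end{align*}
With $h=\bar h+v$ and $\gamma=\gamma_\zeta[v]$, the equation $F(\zeta,v)=0$ says that
\begin{equation}\label{system}
\partial_s\gamma=-2a_\zeta h,\qquad\partial_sh=a_\zeta\LL_\gamma h,\qquad(\gamma,h)|_{s=0}=(\bar g,\bar h).
\end{equation}
We do not impose the relation $h=\Ric(\gamma)$, and we will not need it for non-real $\zeta$.

\smallskip
\emph{Step 1: properties of $F$.}
Let $G=\gamma_\zeta[0]$. In a $\bar g$-orthonormal basis in which $2\bar h$ is diagonal with entries $\mu_j$, the tensor $G$ is diagonal with entries $1-\mu_j+\mu_je^{-s\zeta}$. By Lemmas \ref{structure} and \ref{spiral}, for small $\sigma$ it is invertible, $\|G^{-1}\|_Y\le C$, and
\begin{equation}\label{parab}
\re\big(a_\zeta G^{kl}\xi_k\xi_l\big)\ge c|\xi|^2\qquad\text{for real }\xi .
\end{equation}
The maps $(\zeta,v)\mapsto\nabla^j\gamma_\zeta[v]$, $j\le2$, are holomorphic for the $Y$-norm, and $\|\nabla^j(\gamma_\zeta[v]-G)\|_Y\le C\|v\|_X$. Products are continuous in this norm, so $\gamma_\zeta[v]^{-1}$ is given by a Neumann series for small $v$. By \eqref{lich_exp}, there is $r_1>0$ such that
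\[
F:Q\times\{\|v\|_X<r_1\}\to Y
\]
is holomorphic and bounded by $C$.

When $(\gamma,h)=(G,\bar h)$, every term in \eqref{lich_exp} contains a factor $\nabla\bar h$ or $\nabla^2\bar h$, because $\nabla G$ is a bounded multiple of $\nabla\bar h$. Lemma \ref{structure} gives
\begin{equation}\label{small_err}
\|F(\zeta,0)\|_Y\le C\varepsilon(\sigma).
\end{equation}
By \eqref{lich_exp} again, $\mathcal P_\zeta=D_vF(\zeta,0)$ has the form treated in Lemma \ref{linear}, with $a=a_\zeta$ and $A=a_\zeta G^{-1}$. The terms $E_j$ come from varying $\gamma$, which appears with at most two derivatives. By \eqref{parab}, $\|\mathcal P_\zeta^{-1}\|\le C$.

\smallskip
\emph{Step 2: solving the equation.}
Let $\Psi_\zeta(v)=v-\mathcal P_\zeta^{-1}F(\zeta,v)$. Then $D\Psi_\zeta(0)=0$. By Cauchy's estimates there is $r_2\in(0,r_1/2)$, independent of $\sigma$ and $\zeta$, such that $\|D\Psi_\zeta(v)\|\le\frac12$ for $\|v\|_X\le r_2$. For small $\sigma$, \eqref{small_err} gives $\|\Psi_\zeta(0)\|_X\le r_2/2$.

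So $\Psi_\zeta$ is a contraction of the closed $r_2$-ball, and $F(\zeta,\cdot)$ has exactly one zero $v_\zeta$ in this ball. The iterates $\Psi_\zeta^j(0)$ are holomorphic in $\zeta$ and converge uniformly. Hence
\begin{equation}\label{extension}
Q\ni\zeta\longmapsto\gamma_\zeta[v_\zeta](1)
\end{equation}
is holomorphic and bounded by $C$.

\smallskip
\emph{Step 3: real $\zeta$.}
Let $\zeta\in(\ell,2\ell)$, and put $\gamma(s)=\sigma^{-1}g_{\sigma e^{-s\zeta}}$ and $h(s)=\Ric(\gamma(s))$. By the Ricci flow equation and \eqref{ric_ev}, this pair solves \eqref{system}. So $v=h-\bar h$ satisfies $\gamma=\gamma_\zeta[v]$ and solves the equation $F(\zeta,v)=0$.

The scales $\sigma e^{-s\zeta}$ lie in $[e^{-2}\sigma,\sigma]$. By \eqref{bdd_geo}, the metrics $\gamma(s)$ are uniformly equivalent to $\bar g$, with uniformly bounded $\nabla$-derivatives. By Lemma \ref{structure}, $|D^jh|\le C\varepsilon(\sigma)$ for $1\le j\le6$. In view of \eqref{lich}, the tensor $\partial_sv=a_\zeta\LL_\gamma h$, its first three spatial derivatives and its first time derivative are all bounded by $C\varepsilon(\sigma)$. Since $v(0)=0$, we get $\|v\|_X\le C\varepsilon(\sigma)\le r_2$ for small $\sigma$.

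Therefore $v=v_\zeta$, and \eqref{extension} equals $\sigma^{-1}g_{\sigma e^{-\zeta}}$ for real $\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sector} (Holomorphic extension around the singular time)]
For each $\sigma\le\sigma_0$, Lemma \ref{one_scale} extends $g_\tau$ holomorphically to
\[
\{e^{-2\ell}\sigma<|\tau|<e^{-\ell}\sigma,\ |\arg\tau|<\theta\},
\]
with $|g_\tau|_{g_\sigma}\le C$. If two of these sets meet, their intersection is connected and contains a real interval, on which both extensions equal the given flow. The extensions therefore agree. Together they define a holomorphic map on $S_\theta$, with $\tau_\theta=e^{-\ell}\sigma_0$.

Integrating the Type I bound gives $g_\sigma\le(T/\sigma)^Ng_T$ for some $N$. This yields the growth estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cond} (Conditional uniqueness)]
Choose $\theta\in(\pi/2,\pi)$ such that $q=2\theta/\pi$ satisfies $q\beta>1$. Let $f(\tau)$ be a component of $g^1_\tau(x_1)-L^*g^2_\tau(x_2)$. By Theorem \ref{sector}, $\tau^Nf(\tau)$ is holomorphic and bounded on a sector $S_\theta$, for some integer $N$. For $R$ large, the function
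\[
H(z)=\tau^Nf(\tau),\qquad\tau=(z+R)^{-q},
\]
is thus holomorphic on $\{\re z\ge0\}$ and bounded there by some $C_0$. On the positive real axis, $|H(z)|\le C\exp(-z^{q\beta})$.

We finish with a classical argument. For $\lambda>0$, the function $e^{\lambda z}H(z)$ has exponential type. It is bounded on the positive real axis, and bounded by $C_0$ on the imaginary axis. By the Phragm\'en--Lindel\"of principle in the two quadrants, it is bounded on the half-plane, and hence bounded there by $C_0$. Letting $\lambda\to\infty$ gives $H=0$.

So $f(\tau)=0$ for small $\tau>0$. A closed Ricci flow is real analytic in time in the interior of its interval of existence \cite{K15}. Hence $f$ vanishes on $(0,T]$.
\end{proof}

\section{The rate of convergence at regular points}\label{sec_rate}

\subsection{A Gevrey estimate in time}

We use Kotschwar's local version of Bando's estimates. That the estimate covers the whole time interval, when that interval is short, is shown in the last step of its proof.

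\begin{theorem}[Theorem 1.4 in \cite{K13}]\label{bando}
Given $n$, $r$ and $K$, there are $C,N,\delta_0>0$ with the following property. Let $g(t)$ be a smooth Ricci flow on $U\times[t_0,t_1]$ with $t_1-t_0\le\delta_0$. Suppose that $B_{g(t_0)}(x,3r)\Subset U$ and that $|\Rm|\le K$ on this ball for $t\in[t_0,t_1]$. Then for all such $t$ and all $m\ge0$,
\[
(t-t_0)^{m/2}|\nabla^m\Rm|(x,t)\le CN^{m/2}(m+1)! .
\]
\end{theorem}

\begin{theorem}[Gevrey regularity up to the final time]\label{gevrey}
Let $g(t)$ be a smooth Ricci flow on $U\times[0,T]$, and let $x\in U$. There are $C,\delta>0$ such that
\[
|\partial_t^kg(x,t)|\le C^{k+1}(k!)^2\qquad\text{for }k\ge0,\ t\in[T-\delta,T].
\]
\end{theorem}

\begin{proof}
Let $e_a(t)$ be a $g(t)$-orthonormal frame at $x$ with $\partial_te_a=\Ric(e_a)$, and let $D_t$ be the associated time derivative of tensors. Denote by $J_m(t)$ the array of components of $\nabla^m\Rm(x,t)$ in this frame. For a sequence $J=(J_m)_{m\geq 0}$ of such arrays, put
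\[
\|J\|_r=\sum_{m\ge0}|J_m|\frac{r^m}{m!}.
\]
By Theorem \ref{bando}, there are $\delta>0$, $r_0\in(0,1]$ and $M_0$ with $\|J(t)\|_{r_0}\le M_0$ on $[T-\delta,T]$.

\smallskip
\emph{Step 1: an equation for $J$.}
We have $(D_t-\Delta)\Rm=\Rm*\Rm$. For a tensor $V$ of rank $d$, the commutator $[D_t-\Delta,\nabla]V$ is a sum of at most $C(d+1)$ terms. Up to sign and order of indices, each is a double contraction of $\Rm\otimes\nabla V$ or of $\nabla\Rm\otimes V$. Now
\[
(D_t-\Delta)\nabla^m\Rm=\nabla^m(\Rm*\Rm)+\sum_{i=0}^{m-1}\nabla^{m-1-i}\,[D_t-\Delta,\nabla]\,\nabla^i\Rm .
\]
Expand the right-hand side by the Leibniz rule. Both $\binom{m-1-i}{j}$ and $\binom{m-1-i}{j-1}$ are at most $\binom mj$. So there are at most $C(m+1)^2\binom mj$ double contractions of $\nabla^j\Rm\otimes\nabla^{m-j}\Rm$. Since $\Delta\nabla^m\Rm$ is a trace of $\nabla^{m+2}\Rm$, we obtain
\begin{equation}\label{jet}
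J'=\mathsf LJ+\mathsf B(J,J),
\end{equation}
where $\mathsf L$ is linear, $\mathsf B$ is bilinear, both are independent of $t$, and
\[
|(\mathsf LJ)_m|\le C|J_{m+2}|,\qquad|\mathsf B(J,\tilde J)_m|\le C(m+1)^2\sum_{j=0}^m\binom mj|J_j||\tilde J_{m-j}| .
\]
For $0<r<r'\le1$, the binomial theorem gives $\binom{m+2}{2}r^m(r'-r)^2\le(r')^{m+2}$. Hence
\begin{equation}\label{loss}
\|\mathsf LJ\|_r\le\frac{C_n\|J\|_{r'}}{(r'-r)^2},\qquad\|\mathsf B(J,\tilde J)\|_r\le\frac{C_n\|J\|_{r'}\|\tilde J\|_{r'}}{(r'-r)^2}.
\end{equation}

\smallskip
\emph{Step 2: induction.}
We argue as in Nagumo's proof of the Cauchy--Kovalevskaya theorem, using the inequality
\begin{equation}\label{comb}
\sum_{j=0}^k\binom kj(j!)^2((k-j)!)^2=(k!)^2\sum_{j=0}^k\binom kj^{-1}\le3(k!)^2 .
\end{equation}
Let $A=4e^2C_n(1+3M_0)$. We claim that on $[T-\delta,T]$,
\[
\|J^{(k)}\|_r\le M_0A^k(k!)^2(r_0-r)^{-2k}\qquad\text{for }0<r<r_0 .
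\]
This holds for $k=0$. Assume it up to order $k$, and put $d=r_0-r$ and $r'=r+d/(k+2)$. Then
\[
(r'-r)^{-2}\le4(k+1)^2d^{-2},\qquad(r_0-r')^{-2k}\le e^2d^{-2k}.
\]
Each component of \eqref{jet} involves finitely many $J_m$, so we may differentiate it $k$ times. By \eqref{loss} and \eqref{comb},
\[
\|J^{(k+1)}\|_r\le4C_n(k+1)^2d^{-2}\,(M_0+3M_0^2)\,A^k(k!)^2\,e^2d^{-2k},
\]
which is the claim for $k+1$.

\smallskip
\emph{Step 3: the metric.}
By the claim, the matrix $R_{ab}=\Ric(e_a,e_b)$ has $k$-th derivative bounded by $C_1^{k+1}(k!)^2$. The dual coframe solves $\partial_t\omega^a=-R_{ab}\omega^b$. Induction with \eqref{comb} gives $|\partial_t^k\omega|\le C(3C_1)^k(k!)^2$. Since $g=\sum_a\omega^a\otimes\omega^a$, one more use of \eqref{comb} completes the proof.
\end{proof}

\subsection{Rate of convergence and Borel summation}

\begin{proof}[Proof of Theorem \ref{rate} (Rate of convergence)]
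The equation expresses $\partial_\tau^kg^i$ at $\tau=0$ through spatial derivatives of $g^i_0$. So the two flows have the same Taylor series at $\tau=0$. By Theorem \ref{gevrey} and Taylor's formula, for all $k$ and $\tau\le\delta$,
\[
|g^1_\tau(x)-g^2_\tau(x)|\le2C^{k+1}k!\,\tau^k\le2C(Ck\tau)^k .
\]
For $k=\lfloor(eC\tau)^{-1}\rfloor$ the right-hand side is at most $2Ce^{-k}$. This proves the theorem with $c=(eC)^{-1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_borel} (Reconstruction by Borel summation)]
Let $f(\tau)$ be a component of $g_\tau(x)$, with Taylor series $\sum a_k\tau^k$. The corresponding component of $b$ is $\sum a_ku^k/k!$, which we again call $b$. Say that a function $F$ \emph{has the expansion} on a set if
\[
\Big|F(\tau)-\sum_{j<k}a_j\tau^j\Big|\le C^{k+1}k!\,|\tau|^k
\]
for all $k$ and all small $\tau$ in that set. If one function has the expansion, then a second one has it exactly when their difference is $O(e^{-c/|\tau|})$ for some $c>0$.

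By Theorem \ref{gevrey}, $b$ converges on a disc $|u|<2\delta$, and $f$ has the expansion on the positive real axis. For $\phi=\pm\pi/4$, the truncated Laplace transform
\[
f_\phi(\tau)=\frac1\tau\int_0^{\delta e^{i\phi}}e^{-u/\tau}b(u)\,du
\]
has the expansion on closed subsectors of $|\arg\tau-\phi|<\pi/2$. This is the Gevrey version of the Borel--Ritt theorem \cite{Bal}.

The difference $f-f_\phi$ is thus exponentially small on the positive axis. By Theorems \ref{validity} and \ref{sector}, it is holomorphic and polynomially bounded near $0$ in those subsectors. Apply the two-constants theorem to $\tau\mapsto(f-f_\phi)(\sigma\tau)$ on a fixed annular sector, and let $\sigma\to0$. This shows that $f-f_\phi=O(e^{-c/|\tau|})$ for $|\arg\tau-\phi|\le5\pi/12$.

Hence $f$ has the expansion on $|\arg\tau|\le2\pi/3$. By Watson's theorem \cite[\S8.11]{Har}, a holomorphic function with such an expansion on a sector of opening greater than $\pi$ is the Borel sum of its series. This is the assertion of the corollary.
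\end{proof}

\end{document}
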